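\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\dist}{dist}
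\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\LIM}{LIM}

\begin{document}

\title[Retractions from biduals of $C^*$-algebras]{The Separable $C^*$-Algebras Which Are Lipschitz Retracts of Their Biduals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve Lindenstrauss's retraction problem for every separable $C^*$-algebra $A$. We prove that $A$ is a Lipschitz retract of $A^{**}$ if and only if $B_A$ is a uniformly continuous retract of $B_{A^{**}}$, if and only if $A$ is isomorphic to a complemented subspace of $C[0,1]\oplus\KK(\ell_2)$, if and only if $A$ has a finite composition series whose quotients are subhomogeneous or consist of compact operators. In particular, every separable $C^*$-algebra which is not of type~I is a counterexample to the problem, and a countable group is virtually abelian exactly when its reduced $C^*$-algebra is a Lipschitz retract of its bidual.
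\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and organisation}\label{sec:introduction}

In 1964 Lindenstrauss proved that $c_0$ and the separable $C(K)$-spaces are Lipschitz retracts of their biduals, and asked whether all Banach spaces have this property \cite{Lindenstrauss}. Kalton found a nonseparable space which fails it \cite{Kalton2011}, and proved that it holds for separable spaces with an unconditional finite-dimensional decomposition \cite[Theorem~5.2]{Kalton2012}. The separable problem was settled by Acuaviva \cite{Acuaviva}, who built a space $X$ with a Schauder basis for which there is not even a uniformly continuous retraction of $B_{X^{**}}$ onto $B_X$. Su\'arez de la Fuente has since obtained separable $\mathcal L_\infty$-spaces of this kind \cite{Suarez}. The related linear problem for Lipschitz-free spaces over separable Banach spaces was solved by C\'uth and Kalenda \cite{CuthKalenda}.

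The examples in \cite{Acuaviva,Kalton2011,Suarez} are made for the purpose, by renorming a space along a quotient map which has no uniformly continuous section. They leave two questions untouched. Does the property fail for spaces that occur naturally in analysis? And can it be recognised from the linear structure? We answer both for $C^*$-algebras, the class whose commutative members gave Lindenstrauss his positive examples.

We write $\M_n$ for the complex $n\times n$ matrices with the operator norm, $\KK(\ell_2)$ for the compact operators on $\ell_2$, and $\Omega^{(n)}$ for the $n$th derived set of a topological space $\Omega$. A $C^*$-algebra is \emph{subhomogeneous} if the dimensions of its irreducible representations are bounded by an integer.

\begin{theorem}\label{thm:main}
For a separable $C^*$-algebra $A$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
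\item\label{it:lip} $A$ is a Lipschitz retract of $A^{**}$.
\item\label{it:unif} $B_A$ is a uniformly continuous retract of $B_{A^{**}}$.
\item\label{it:lin} As a Banach space, $A$ is isomorphic to a complemented subspace of $C[0,1]\oplus\KK(\ell_2)$.
\item\label{it:series} There are closed ideals $0=A_0\subseteq A_1\subseteq\dots\subseteq A_\ell=A$ such that each $A_j/A_{j-1}$ is either subhomogeneous or $*$-isomorphic to a $C^*$-subalgebra of $\KK(\ell_2)$.
\item\label{it:sub} For some $n\in\N$, the algebra $A$ has no $C^*$-subalgebra $*$-isomorphic to $C_0(\Omega;\M_n)$ with $\Omega$ locally compact and $\Omega^{(n)}\neq\emptyset$.
\end{enumerate}
\end{theorem}

Condition~\ref{it:series} is very restrictive, so among $C^*$-algebras the counterexamples are the rule.

\begin{corollary}\label{cor:examples}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The conditions of Theorem~\ref{thm:main} fail for every separable $C^*$-algebra which is not of type~I. The only simple ones which satisfy them are $\M_n$ and $\KK(\ell_2)$. In particular, they fail for the CAR algebra, the Cuntz algebras and the irrational rotation algebras.
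\item For a countable discrete group $\Gamma$, they hold for $C^*_r(\Gamma)$, or for $C^*(\Gamma)$, if and only if $\Gamma$ is virtually abelian.
\item For a compact metric space $K$, they hold for $C(K;\KK(\ell_2))$ if and only if $K^{(n)}=\emptyset$ for some $n\in\N$.
\end{enumerate}
\end{corollary}

By part~(c), the threshold is crossed already at a countable compact space. The algebra $C([0,\omega^\omega];\KK(\ell_2))$ is a counterexample with separable dual, which the construction of \cite{Acuaviva} cannot give; see \cite[Remark~5.5]{Acuaviva}. Theorem~\ref{thm:main} also shows that the retraction property passes to $C^*$-subalgebras and to quotients, and it has consequences for the uniform classification of spheres; see Corollaries~\ref{cor:permanence} and~\ref{cor:spheres}.

\subsection{Idea of the proof and organisation}
Our obstruction does not come from a quotient map. It comes from the nonamenability of free groups.

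Let $T_k$ be the countably branching tree of height $k$, with its natural compact topology, and let $E$ be finite-dimensional. Suppose that all the spaces $C(T_k;E)$ have retractions from their bidual balls with one modulus of continuity. We show that every finitely generated group then has a nonlinear invariant mean with values in $B_E$ and the same modulus. To do so, we label the tree by words in the generators, and switch on a function on the group in many small steps along one branch. A retraction returns continuous functions, so its output is insensitive to a generic prolongation of the branch. It is also almost insensitive to an interlacing of the steps. These two facts give an approximate trace identity on the semigroup of ultrafilters on words, and a minimal idempotent turns that identity into invariance.

For $E=\M_n$ and free groups, the means cannot have a modulus independent of $n$ and of the number of generators. On the other hand, a separable $C^*$-algebra which fails~\ref{it:series} contains all the spaces $C(T_k;\M_n)$ as $1$-complemented subspaces. This proves the hard implication. The converse reduces, by lifting, to Lindenstrauss's theorem and a retraction onto $\KK(\ell_2)$.

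Several ideas are borrowed. Interlacing is Kalton's device \cite{Kalton2007}, and idempotent ultrafilters were applied to uniformly continuous functions on the sphere of $c_0$ by Gowers \cite{Gowers}. The almost invariant operator in Section~\ref{sec:matrices} is a truncation of the one used by Pytlik and Szwarc for uniformly bounded representations of free groups \cite{PytlikSzwarc}; see also \cite[Chapter~2]{Pisier}. We combine it with the usual averaging along geodesics of a tree. The retraction in Proposition~\ref{prop:compact} is a two-sided form of the cut-off constructions in \cite{Lindenstrauss,Kalton2012}. The contribution of this paper is Theorem~\ref{thm:main}, together with the passage from trees of finite height to invariant means. We prove the auxiliary Propositions~\ref{prop:matrices} and~\ref{prop:compact} in full, but claim no priority for them.

Section~\ref{sec:preliminaries} collects the results that we quote. The means are constructed in Section~\ref{sec:means}, and ruled out for matrix algebras in Section~\ref{sec:matrices}. In Section~\ref{sec:trees} we find the trees inside a $C^*$-algebra. Section~\ref{sec:classification} contains the positive results, the proof of Theorem~\ref{thm:main}, and its consequences.

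\section{Notation and preliminary results}\label{sec:preliminaries}

The closed unit ball of a Banach space $X$ is $B_X$, and $X$ is regarded as a subspace of $X^{**}$. A \emph{modulus} is a nondecreasing function $\varrho\colon[0,\infty)\to[0,\infty)$ with $\varrho(r)\to0$ as $r\to0$. A map $F$ \emph{has modulus} $\varrho$ if $\norm{F(x)-F(y)}\leq\varrho(\norm{x-y})$ for all $x,y$. Every uniformly continuous map between balls has a modulus.

The following transfer principle is immediate; compare \cite[Lemma~5.3]{Acuaviva}.

\begin{lemma}\label{lem:transfer}
Let $U\colon Y\to X$ and $V\colon X\to Y$ be bounded linear maps with $VU=I_Y$. If $R\colon X^{**}\to X$ is a Lipschitz retraction, then so is $VRU^{**}\colon Y^{**}\to Y$. If $U$ and $V$ are contractions and $R\colon B_{X^{**}}\to B_X$ is a retraction with modulus $\varrho$, then $VRU^{**}$ is a retraction of $B_{Y^{**}}$ onto $B_Y$ with modulus $\varrho$.
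\end{lemma}

For $k\geq0$, let $T_k$ be the set of sequences in $\N$ of length at most $k$, including the empty sequence $\emptyset$. We write $s\preceq t$ if $s$ is an initial segment of $t$, and put
\begin{equation*}
    \langle s\rangle=\{t\in T_k:s\preceq t\}.
\end{equation*}
These \emph{cones} and their complements generate a topology which makes $T_k$ a countable compact metrisable space with $T_k^{(k)}=\{\emptyset\}$. A basic neighbourhood of $t$ is obtained from $\langle t\rangle$ by removing the cones of finitely many immediate successors of $t$. The functions $\ind_{\langle s\rangle}$ are linearly independent and span a dense subspace of $C(T_k)$. If $E$ is finite-dimensional, then $C(T_k;E)^{**}=\ell_\infty(T_k;E)$.

\begin{definition}
Let $G$ be a group and $E$ a Banach space. For $\kappa\colon G\to B_E$ and $g\in G$, put $\kappa_g(h)=\kappa(gh)$. An \emph{invariant mean on $G$ with values in $B_E$} is a map $\mu\colon B_{\ell_\infty(G;E)}\to B_E$ which sends each constant function to its value and satisfies $\mu(\kappa_g)=\mu(\kappa)$ for all $\kappa$ and $g$.
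\end{definition}

No linearity is required. For instance, $\kappa\mapsto\frac12(\sup\kappa+\inf\kappa)$ is a $1$-Lipschitz invariant mean on any group, with values in $[-1,1]$.

For a semigroup $W$, the set $\beta W$ of ultrafilters on $W$ is a compact right topological semigroup. Its product is characterised by
\begin{equation}\label{eq:product}
    \lim_{w\to pq}F(w)=\lim_{a\to p}\lim_{b\to q}F(ab)
\end{equation}
for maps $F$ from $W$ into a compact Hausdorff space. Every compact right topological semigroup $\Sigma$ contains a minimal idempotent $u$, and for such $u$ the set $u\Sigma u$ is a group with identity $u$. See \cite[Sections~2.2 and~4.1]{HindmanStrauss}.

Ideals of $C^*$-algebras are closed and two-sided. For a positive element $b$ of a $C^*$-algebra $A$, let $\her(b)=\overline{bAb}$. We shall use the following standard facts.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:dim} Let $I_n$ be the intersection of the kernels of the irreducible representations of $A$ of dimension at most $n$, with $I_0=A$. The irreducible representations of $A/I_n$ have dimension at most $n$, and those of $I_n$ have dimension greater than $n$ \cite[3.6.3]{Dixmier}. Hence $I_{n-1}/I_n$ is \emph{$n$-homogeneous}, meaning that all its irreducible representations have dimension $n$. The condition $I_n=0$ passes to subalgebras and quotients.

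\item\label{F:socle} A nonzero projection $p\in A$ is \emph{minimal} if $pAp=\C p$. The $C^*$-subalgebra $\soc(A)$ generated by the minimal projections is an ideal, and is $*$-isomorphic to an algebra of compact operators \cite[Theorem~1.2]{GhasemiKoszmider}. Every $C^*$-algebra of compact operators is $*$-isomorphic to a $c_0$-sum of algebras $\KK(H_i)$ \cite[4.7.20]{Dixmier}.

\item\label{F:lift} If $J$ is an ideal of $A$ and $A/J$ is separable and nuclear, then the quotient map has a contractive linear right inverse \cite{ChoiEffros}. Thus $A$ is isomorphic to $J\oplus A/J$ as a Banach space.

\item\label{F:fell} Let $A$ be $n$-homogeneous, and let $Z$ be the compact space of all $*$-homomorphisms $A\to\M_n$, including $0$, with the topology of pointwise convergence. Evaluation identifies $A$ with the algebra of those $f\in C(Z;\M_n)$ such that $f(0)=0$ and $f(u\pi u^*)=uf(\pi)u^*$ for all $\pi\in Z$ and all unitaries $u\in\M_n$ \cite[Theorem~3.2]{Fell}.

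\item\label{F:cone} The cone $C_0((0,1];\M_n)$ is projective: every $*$-homomorphism from it into a quotient $A/J$ lifts to a $*$-homomorphism into $A$ \cite[Theorem~10.2.1]{Loring}.
\end{enumerate}

\section{From retractions to invariant means}\label{sec:means}

This section makes no use of operator algebras, and the scalars may be real or complex.

\begin{theorem}\label{thm:means}
Let $E$ be a finite-dimensional Banach space and let $\varrho$ be a modulus. Suppose that, for every $k\in\N$, there is a retraction
\begin{equation*}
    R_k\colon B_{\ell_\infty(T_k;E)}\longrightarrow B_{C(T_k;E)}
\end{equation*}
with modulus $\varrho$. Then every finitely generated group $G$ has an invariant mean with values in $B_E$ and with modulus $\varrho$.
\end{theorem}

\begin{proof}
Let $S$ be a nonempty finite generating set of $G$ which is closed under inverses. Let $W$ be the free monoid of words in the alphabet $S$. For $w\in W$, write $|w|$ for its length and $\bar w\in G$ for the product of its letters. Fix a free ultrafilter $\UU$ on $\N$ and a Banach limit $\LIM$. Both can be applied to sequences in the compact convex set $B_E$, and both preserve upper bounds on distances.

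\smallskip
\noindent\emph{Step 1: labelling the tree.}
Identify the alphabet $\N$ of $T_k$ with $S\times\N$. A node $t$ then consists of a word $w\in W$ and a sequence of $|w|$ integers, and we put $\bar t=\bar w$. For $|w|\leq k$ and $\bn=(n_1,\dots,n_k)\in\N^k$, let $w[\bn]$ be the node with word $w$ and integers $n_1,\dots,n_{|w|}$.

The finite group $\Sym(S)^k$ acts on $T_k$, its $i$th factor permuting the letter in position $i$ and leaving the integers alone. This action preserves $\preceq$. It therefore induces an isometric action on $\ell_\infty(T_k;E)$ which preserves $C(T_k;E)$. The average of the maps $\sigma^{-1}R_k\sigma$ over $\sigma\in\Sym(S)^k$ is again a retraction with modulus $\varrho$. We may thus assume that $R_k$ commutes with the action.

\smallskip
\noindent\emph{Step 2: the test functions.}
Fix $m\in\N$. Let $\kappa\colon G\to B_E$, let $v,w_1,\dots,w_m\in W$ have total length $l\leq k$, and let $\bn\in\N^k$. Consider the nodes
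\begin{equation*}
    \beta_i=(vw_1\cdots w_i)[\bn]\qquad(0\leq i\leq m),
\end{equation*}
and define $f\in B_{\ell_\infty(T_k;E)}$ by
\begin{equation}\label{eq:test}
    f(t)=\frac{\#\{0\leq i\leq m:\beta_i\preceq t\}}{m+1}\;\kappa(\bar v^{-1}\bar t).
\end{equation}
Put
\begin{equation*}
    \psi_k(\kappa;v;w_1,\dots,w_m)=\lim_{n_1\to\UU}\cdots\lim_{n_k\to\UU}(R_kf)(\beta_m).
\end{equation*}
We record two properties of this vector.

First, it depends on $v$ only through $|v|$. Indeed, let $|v'|=|v|$. Choose $\sigma\in\Sym(S)^k$ which takes $v$ to $v'$ and is the identity in all later positions. For a node $t$ with word $vw$, the node $\sigma t$ has word $v'w$, and the argument of $\kappa$ in \eqref{eq:test} is $\bar w$ in both cases. So $\sigma$ carries the function $f$ and the node $\beta_m$ to their counterparts for $v'$, and $R_k$ commutes with $\sigma$.

Secondly, if $a\in W$ and $l+|a|\leq k$, then
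\begin{equation}\label{eq:prolong}
    \psi_k(\kappa;v;w_1,\dots,w_m)=\lim_{n_1\to\UU}\cdots\lim_{n_k\to\UU}(R_kf)\bigl((vw_1\cdots w_ma)[\bn]\bigr).
\end{equation}
To see this, suppose that $a$ is nonempty and fix $n_1,\dots,n_l$. This fixes $f$ and $\beta_m$. As $n_{l+1}\to\infty$, the node $(vw_1\cdots w_ma)[\bn]$ converges to $\beta_m$, uniformly in the later integers. Since $R_kf$ is continuous, \eqref{eq:prolong} follows.

Choose a word $v_j$ of each length $j$, and define
\begin{equation*}
    \Psi(\kappa;w_1,\dots,w_m)=\LIM_{j}\,\lim_{k\to\UU}\psi_k(\kappa;v_j;w_1,\dots,w_m).
\end{equation*}
As a function of $\kappa$, this has modulus $\varrho$. If $\kappa$ is constant with value $x$, then $f$ is continuous and $(R_kf)(\beta_m)=f(\beta_m)=x$. Hence $\Psi(\kappa;w_1,\dots,w_m)=x$ in that case.

\smallskip
\noindent\emph{Step 3: the trace inequality.}
Let $a_0,b_1,a_1,\dots,b_m,a_m\in W$ and put $g=\bar a_0$. We claim that
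\begin{equation}\label{eq:trace}
    \bigl\|\Psi(\kappa;a_0b_1,\dots,a_{m-1}b_m)-\Psi(\kappa_g;b_1a_1,\dots,b_ma_m)\bigr\|\leq\varrho\Bigl(\frac1{m+1}\Bigr).
\end{equation}
Fix $v$, a sufficiently large $k$, and $\bn$. Let $f$ and $\beta_i$ correspond to the data $(\kappa;v;a_0b_1,\dots,a_{m-1}b_m)$, and let $f'$ and $\beta_i'$ correspond to $(\kappa_g;va_0;b_1a_1,\dots,b_ma_m)$. The word of $\beta_i'$ is that of $\beta_i$ followed by $a_i$, so
\begin{equation*}
    \beta_0\preceq\beta_0'\preceq\beta_1\preceq\beta_1'\preceq\dots\preceq\beta_m\preceq\beta_m'.
\end{equation*}
Thus the two counting functions in \eqref{eq:test} differ by at most $1$. The other factors agree, because
\begin{equation*}
    \kappa_g\bigl((\bar vg)^{-1}\bar t\bigr)=\kappa(\bar v^{-1}\bar t).
\end{equation*}
Therefore $\norm{f-f'}\leq1/(m+1)$, and
\begin{equation*}
    \norm{(R_kf)(\beta_m')-(R_kf')(\beta_m')}\leq\varrho\Bigl(\frac1{m+1}\Bigr).
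\end{equation*}
Take the iterated limit in $\bn$, applying \eqref{eq:prolong} with $a=a_m$ to the first term. Then take the limit in $k$, and finally the Banach limit with $v=v_j$. The initial word $v_ja_0$ may be replaced by $v_{j+|a_0|}$, and $\LIM$ is shift invariant. This gives \eqref{eq:trace}.

\smallskip
\noindent\emph{Step 4: a minimal idempotent.}
For $g\in G$, let $\Sigma_g$ be the closed set of ultrafilters on $W$ which contain $\{w:\bar w=g\}$. By \eqref{eq:product}, we have $\Sigma_g\Sigma_h\subseteq\Sigma_{gh}$. In particular, $\Sigma_e$ is a compact right topological semigroup. Fix a minimal idempotent $u\in\Sigma_e$. We claim that, for every $g\in G$, there are $p\in\Sigma_g$ and $q\in\Sigma_{g^{-1}}$ such that
\begin{equation}\label{eq:unit}
    pq=qp=u.
\end{equation}
Choose words $w,w'$ representing $g,g^{-1}$, and put $p=uwu$ and $q_0=uw'u$. The products $pq_0$ and $q_0p$ belong to the group $u\Sigma_eu$. Let $r$ and $r'$ be their respective inverses there, and put $q=q_0r\in\Sigma_{g^{-1}}$. Then $pq=u$ and $r'q_0p=u$. Consequently,
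\begin{equation*}
    q=uq=r'q_0pq=r'q_0u=r'q_0,
\end{equation*}
and so $qp=u$ as well.

Now define
\begin{equation*}
    \mu_m(\kappa)=\lim_{w_1\to u}\cdots\lim_{w_m\to u}\Psi(\kappa;w_1,\dots,w_m).
\end{equation*}
Given $g$, choose $p,q$ as in \eqref{eq:unit}, and apply to \eqref{eq:trace} the iterated limit
\begin{equation*}
    \lim_{a_0\to p}\lim_{b_1\to q}\lim_{a_1\to p}\cdots\lim_{b_m\to q}\lim_{a_m\to p}.
\end{equation*}
Here $\bar a_0=g$ on a set belonging to $p$. By \eqref{eq:product}, the first term of \eqref{eq:trace} becomes $\mu_m(\kappa)$, since $pq=u$. The second becomes $\mu_m(\kappa_g)$, since $qp=u$. Hence
\begin{equation*}
    \norm{\mu_m(\kappa)-\mu_m(\kappa_g)}\leq\varrho\Bigl(\frac1{m+1}\Bigr).
\end{equation*}
Each $\mu_m$ has modulus $\varrho$ and sends constant functions to their values. The map $\mu(\kappa)=\lim_{m\to\UU}\mu_m(\kappa)$ is therefore the required mean.
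\end{proof}

\section{The matrix obstruction}\label{sec:matrices}

We next show that the conclusion of Theorem~\ref{thm:means} cannot hold uniformly for matrix algebras.

\begin{proposition}\label{prop:matrices}
There is no modulus $\varrho$ such that, for every $n$, every finitely generated free group has an invariant mean with values in $B_{\M_n}$ and with modulus $\varrho$.
\end{proposition}

\begin{proof}
Suppose that $\varrho$ is such a modulus. Fix an even integer $D\geq2$ and an integer $N\geq2$. Let $G$ be the free group on $D/2$ generators, and let $S$ be the set of generators and their inverses. We view $G$ as the $D$-regular tree with edges $\{t,ts\}$, $s\in S$, on which $G$ acts by left translations. Write $|t|=\dist(e,t)$.

Since $G$ is residually finite, it has a finite quotient $\Gamma$ into which the ball
\begin{equation*}
    L=\{t\in G:|t|\leq N^2+N\}
\end{equation*}
maps injectively. We regard $L$ as a subset of $\Gamma$, and identify $\BB(\ell_2(\Gamma))$ with $\M_n$, where $n=|\Gamma|$. Let $\lambda$ be the left regular representation of $\Gamma$. Both $\Gamma$ and $G$ act isometrically on $\M_n$ by $g\cdot z=\lambda(g)z\lambda(g)^*$.

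Let $\mu$ be an invariant mean on $G$ with values in $B_{\M_n}$ and modulus $\varrho$. Replacing it by $\kappa\mapsto|\Gamma|^{-1}\sum_{\gamma\in\Gamma}\gamma^{-1}\cdot\mu(\gamma\cdot\kappa)$, where $\gamma$ acts on the values of $\kappa$, we may assume that
\begin{equation}\label{eq:equivariant}
    \mu(g\cdot\kappa)=g\cdot\mu(\kappa)\qquad(g\in G).
\end{equation}

Put $\chi(r)=\max\{1-r/N^2,0\}$. For distinct $t,g\in G$, let $t^g$ be the neighbour of $t$ which lies towards $g$. Define $x\in\M_n$ by
\begin{equation*}
    x\delta_t=D^{-1/2}\chi(|t|)\,\delta_{t^e}\qquad(t\in L\setminus\{e\}),
\end{equation*}
and let $x$ vanish on the remaining basis vectors. A matrix with at most one nonzero entry in each column and at most $j$ in each row has norm at most $\sqrt j$ times the largest modulus of an entry. In particular, $\norm x\leq1$.

Let $|g|\leq N$. Then $g\cdot x$ sends $\delta_t$ to $D^{-1/2}\chi(\dist(g,t))\delta_{t^g}$ for $t\in L\setminus\{g\}$, and vanishes on the remaining basis vectors. If $t$ is not on the segment $[e,g]$, then $t^g=t^e$ and $|\chi(\dist(g,t))-\chi(|t|)|\leq1/N$. These columns of $g\cdot x-x$ therefore form a matrix of norm at most $1/N$. On the segment, the maps $t\mapsto t^e$ and $t\mapsto t^g$ are injective. So the corresponding columns of $x$, and those of $g\cdot x$, form matrices of norm at most $D^{-1/2}$. Thus
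\begin{equation}\label{eq:almost}
    \norm{g\cdot x-x}\leq\eps:=2D^{-1/2}+N^{-1}\qquad(|g|\leq N).
\end{equation}

For $g\in G$, let $g_0,g_1,\dots$ be the geodesic from $e$ to $g$, continued by $g_i=g$ for $i\geq|g|$. Define
\begin{equation*}
    \kappa(g)=\frac1N\sum_{i=0}^{N-1}g_i\cdot x,\qquad y=\mu(\kappa).
\end{equation*}
By \eqref{eq:almost}, $\kappa$ is within $\eps$ of the constant function $x$, whence
\begin{equation}\label{eq:near}
    \norm{y-x}\leq\varrho(\eps).
\end{equation}
For $s\in S$, the sequences $(sg_i)_i$ and $((sg)_i)_i$ are the geodesics to $sg$ from the adjacent vertices $s$ and $e$. One is obtained from the other by deleting its first term, so $\norm{s\cdot\kappa(g)-\kappa(sg)}\leq2/N$. Using \eqref{eq:equivariant} and invariance, we get
\begin{equation}\label{eq:fixed}
    \norm{s\cdot y-y}=\norm{\mu(s\cdot\kappa)-\mu(\kappa_s)}\leq\varrho(2/N).
\end{equation}

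Consider the unit vector $\xi=D^{-1/2}\sum_{s\in S}\delta_s$ and the functional
\begin{equation*}
    \Delta(z)=\langle z\xi,\delta_e\rangle-\langle z\delta_e,\xi\rangle\qquad(z\in\M_n),
\end{equation*}
which has norm at most $2$. Since $x\xi=\chi(1)\delta_e$ and $x\delta_e=0$, we have $\Delta(x)=1-N^{-2}$. Moreover, $\langle(s\cdot y)\delta_s,\delta_e\rangle=\langle y\delta_e,\delta_{s^{-1}}\rangle$ and $S=S^{-1}$, so
\begin{equation*}
    \Delta(y)=D^{-1/2}\sum_{s\in S}\langle(y-s\cdot y)\delta_s,\delta_e\rangle.
\end{equation*}
Together with \eqref{eq:near} and \eqref{eq:fixed}, this yields
\begin{equation*}
    1-N^{-2}\leq2\varrho(2D^{-1/2}+N^{-1})+\sqrt D\,\varrho(2/N).
\end{equation*}
Letting $N\to\infty$ gives $1\leq2\varrho(3D^{-1/2})$, which is false for large $D$.
\end{proof}

\begin{corollary}\label{cor:obstruction}
Let $X$ be a Banach space. Suppose that, for all $k,n\in\N$, there are linear contractions $U\colon C(T_k;\M_n)\to X$ and $V\colon X\to C(T_k;\M_n)$ such that $VU$ is the identity. Then $B_X$ is not a uniformly continuous retract of $B_{X^{**}}$.
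\end{corollary}

\begin{proof}
By Lemma~\ref{lem:transfer}, a retraction with modulus $\varrho$ would give the hypothesis of Theorem~\ref{thm:means} for every $E=\M_n$, with this same $\varrho$. This contradicts Proposition~\ref{prop:matrices}.
\end{proof}

\section{Trees inside a \texorpdfstring{$C^*$}{C*}-algebra}\label{sec:trees}

The \emph{socle series} of a $C^*$-algebra $I$ is the sequence of ideals defined by
\begin{equation*}
    J_0=0,\qquad J_{k+1}/J_k=\soc(I/J_k).
\end{equation*}
It is the noncommutative form of the Cantor--Bendixson derivation; see \cite{GhasemiKoszmider}. We first show that an element which survives $k$ steps supports a tree of height $k$.

We shall repeatedly use the following consequence of the Cauchy--Schwarz inequality. If $\varphi$ is a state and $h$ is a positive contraction with $\varphi(h)=1$, then $\varphi(hz)=\varphi(zh)=\varphi(z)$ for all $z$.

\begin{lemma}\label{lem:tree}
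Let $I$ be a separable $C^*$-algebra with socle series $(J_k)$, and let $b\in I\setminus J_k$ be positive. Then there are positive contractions $h_t\in\her(b)$ and states $\varphi_t$ of $I$, indexed by $t\in T_k$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $h_sh_t=h_t$ if $s\prec t$, and $h_sh_t=0$ if $s$ and $t$ are incomparable;
\item $\varphi_t(h_s)=\ind_{\langle s\rangle}(t)$ for all $s,t\in T_k$;
\item the map $t\mapsto\varphi_t$ is weak star continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$, take $h_\emptyset=b/\norm b$ and a state which norms it.

Suppose that the result holds for $k$, and let $b\notin J_{k+1}$. Choose $\eps>0$ such that $c=(b-\eps)_+\notin J_{k+1}$. Put $h_\emptyset=\min\{b/\eps,1\}\in\her(b)$, defined by functional calculus. This element acts as a unit on $\her(c)$.

Let $q\colon I\to I/J_k$ be the quotient map. The hereditary subalgebra $q(\her(c))=\her(q(c))$ is infinite-dimensional. Otherwise it would be spanned by its minimal projections, which are also minimal in $I/J_k$, and this would force $c\in J_{k+1}$. Every infinite-dimensional $C^*$-algebra has a positive element with infinite spectrum. Hence there is a positive $a\in\her(c)$ such that $q(a)$ has infinite spectrum. Choose nonnegative functions $f_j\in C_c(0,\infty)$, $j\in\N$, with disjoint supports, none of which vanishes identically on that spectrum. The elements $b_j=f_j(a)\in\her(c)$ are positive and mutually orthogonal, and none lies in $J_k$.

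The induction hypothesis gives systems $(h^j_t,\varphi^j_t)_{t\in T_k}$ with $h_t^j\in\her(b_j)$. The set of positive functionals of norm at most $1$ on $I$ is weak star compact and metrisable; fix a compatible metric. By continuity at the root, after discarding the cones of finitely many successors of the root and reindexing, we may assume that every $\varphi^j_t$ is within $1/j$ of $\varphi^j_\emptyset$. Passing to a subsequence, we may also assume that $(\varphi^j_\emptyset)_j$ converges to some $\varphi_\emptyset$.

Index the $j$th system by the cone of the $j$th successor of the root of $T_{k+1}$, and place $h_\emptyset$ and $\varphi_\emptyset$ at the root. Conditions~(a) and~(c) follow from the construction. Since $\varphi^j_t(h^j_\emptyset)=1$, we have
\begin{equation*}
    \varphi_t^j(h_\emptyset)=\varphi_t^j(h_\emptyset h^j_\emptyset)=1,\qquad
    \varphi_t^j(h^i_s)=\varphi_t^j(h^i_sh^j_\emptyset)=0\quad(i\neq j).
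\end{equation*}
Letting $j\to\infty$ gives $\varphi_\emptyset(h_\emptyset)=1$ and $\varphi_\emptyset(h^i_s)=0$. Thus $\varphi_\emptyset$ is a state and~(b) holds.
\end{proof}

Inside an ideal whose irreducible representations are large, the tree can be given matrix coefficients.

\begin{proposition}\label{prop:trees}
Let $A$ be a separable $C^*$-algebra which fails condition~\ref{it:series} of Theorem~\ref{thm:main}, and let $k,n\in\N$. Then there are linear contractions
\begin{equation*}
    U\colon C(T_k;\M_n)\longrightarrow A,\qquad V\colon A\longrightarrow C(T_k;\M_n)
\end{equation*}
such that $VU$ is the identity. Moreover, $A$ contains a $*$-isomorphic copy of $C_0(\Omega;\M_n)$ for some locally compact $\Omega$ with $\Omega^{(k)}\neq\emptyset$.
\end{proposition}

\begin{proof}
Let $I=I_n$ be the ideal in~\ref{F:dim}, and let $(J_j)$ be its socle series. If $J_k=I$, then the chain $J_0\subseteq\dots\subseteq J_k\subseteq A$ would satisfy~\ref{it:series}, by~\ref{F:dim} and~\ref{F:socle}. Hence $I$ has an irreducible representation $\pi$ which vanishes on $J_k$. Its dimension is greater than $n$.

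Fix an $n$-dimensional subspace $H_0$ of the representation space. The elements $a\in I$ such that $H_0$ reduces $\pi(a)$ form a $C^*$-algebra. By Kadison's transitivity theorem for self-adjoint elements, restriction to $H_0$ maps this algebra onto $\BB(H_0)\cong\M_n$. By~\ref{F:cone}, evaluation at $1$ lifts to a $*$-homomorphism
\begin{equation*}
    \psi\colon C_0((0,1];\M_n)\longrightarrow I.
\end{equation*}
Let $\iota$ be the identity function on $(0,1]$, let $e_{ij}$ be the matrix units, and put
\begin{equation*}
    b=\psi(\iota e_{11}),\qquad x_i=\psi(\iota e_{i1})\quad(1\leq i\leq n).
\end{equation*}
Then $\pi(b)\neq0$, so $b\notin J_k$. Also $x_i^*x_j=\delta_{ij}b^2$. The polar decompositions $x_i=v_ib$ in $I^{**}$ therefore satisfy $v_i^*v_j=\delta_{ij}p$, where $p$ is the support projection of $b$. For $z\in\her(b)$, the elements $v_iz$ and $v_izv_j^*$ belong to $I$, as one sees by approximating $z$ from $bIb$. Consequently,
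\begin{equation*}
    \Theta\colon\M_n\otimes\her(b)\longrightarrow I,\qquad\Theta\Bigl(\sum_{i,j}e_{ij}\otimes z_{ij}\Bigr)=\sum_{i,j}v_iz_{ij}v_j^*,
\end{equation*}
is an injective $*$-homomorphism. Let $(h_t,\varphi_t)_{t\in T_k}$ be given by Lemma~\ref{lem:tree}, and write $h=h_\emptyset$.

Define $U$ on a dense subspace by linearity and the formula
\begin{equation*}
    U(y\ind_{\langle s\rangle})=\Theta(y\otimes h_s)\qquad(y\in\M_n,\ s\in T_k).
\end{equation*}
To estimate its norm, let $F\subseteq T_k$ be finite, nonempty and closed under initial segments. For $s\in F$, put
\begin{equation*}
    \chi_s=\ind_{\langle s\rangle}-\sum_{s'}\ind_{\langle s'\rangle},\qquad g_s=h_s-\sum_{s'}h_{s'},
\end{equation*}
where $s'$ runs over the immediate successors of $s$ in $F$. The $\chi_s$ are the indicator functions of a partition of $T_k$ into nonempty sets, and have the same span as the functions $\ind_{\langle s\rangle}$, $s\in F$. By Lemma~\ref{lem:tree}(a), the $g_s$ are positive, and their sum is $h$. Hence, for $y_s\in\M_n$,
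\begin{equation*}
    \Bigl\|U\Bigl(\sum_{s\in F}y_s\chi_s\Bigr)\Bigr\|=\Bigl\|\sum_{s\in F}y_s\otimes g_s\Bigr\|\leq\max_{s\in F}\norm{y_s}=\Bigl\|\sum_{s\in F}y_s\chi_s\Bigr\|.
\end{equation*}
Thus $U$ extends to a contraction on $C(T_k;\M_n)$.

For $a\in A$ and $t\in T_k$, put
\begin{equation*}
    (Va)(t)=\bigl(\varphi_t((v_ih)^*a(v_jh))\bigr)_{i,j=1}^n.
\end{equation*}
The elements $(v_ih)^*a(v_jh)$ lie in $I$, so $Va$ is continuous by Lemma~\ref{lem:tree}(c). The row $(v_1h,\dots,v_nh)$ has norm at most $1$, and states are completely contractive. Hence $V$ is a contraction. Finally,
\begin{equation*}
    \bigl(VU(y\ind_{\langle s\rangle})\bigr)(t)=\varphi_t(hh_sh)\,y=\varphi_t(h_s)\,y=\ind_{\langle s\rangle}(t)\,y,
\end{equation*}
so $VU$ is the identity.

For the last assertion, observe that the $h_s$ commute, and so generate an algebra $C_0(\Omega)$. Each $\varphi_t$ takes only the values $0$ and $1$ on these positive contractions, and is therefore a character of $C_0(\Omega)$. By Lemma~\ref{lem:tree}(b) and~(c), this defines a continuous injection of $T_k$ into $\Omega$. Thus $\Omega^{(k)}\neq\emptyset$, and $\Theta(\M_n\otimes C_0(\Omega))$ is the required subalgebra.
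\end{proof}

\section{The classification}\label{sec:classification}

Only one positive result is needed besides Lindenstrauss's theorem. Recall that $\KK(\ell_2)^{**}=\BB(\ell_2)$.

\begin{proposition}\label{prop:compact}
There is a $38$-Lipschitz retraction of $\BB(\ell_2)$ onto $\KK(\ell_2)$.
\end{proposition}

\begin{proof}
Let $Q_n$ be the projection onto the coordinates $n,n+1,\dots$. For $T\in\BB(\ell_2)$, put
\begin{equation*}
    a_n(T)=\max\{\norm{Q_nT},\norm{TQ_n}\},\qquad d(T)=\lim_{n\to\infty}a_n(T).
\end{equation*}
These functions are $1$-Lipschitz, the sequence $(a_n(T))_n$ is nonincreasing, and $d(T)=0$ exactly when $T$ is compact.

If $d(T)=0$, put $G(T)=0$. Otherwise, let $D_T$ be the diagonal operator with entries $(d(T)/a_n(T))^{1/2}$, and put $G(T)=D_TTD_T$. In this case $I-D_T$ is compact, and hence so is $T-G(T)$. Thus $R(T)=T-G(T)$ is a retraction onto $\KK(\ell_2)$.

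We first prove that
\begin{equation}\label{eq:twelve}
    \norm{G(T)}\leq12\,d(T).
\end{equation}
Assume that $d=d(T)>0$. For $i\geq0$, let $E_i$ be the projection onto the coordinates $n$ with $4^id\leq a_n(T)<4^{i+1}d$. These projections sum strongly to the identity. Moreover, $\norm{D_TE_i}\leq2^{-i}$, and both $E_iT$ and $TE_i$ have norm at most $4^{i+1}d$. Therefore
\begin{equation*}
    \norm{E_iG(T)E_j}\leq2^{-i-j}\,4^{\min\{i,j\}+1}d=4d\,2^{-|i-j|}.
\end{equation*}
Summing over the block diagonals gives \eqref{eq:twelve}.

Now let $\delta=\norm{T-T'}$, and suppose that $d=d(T)\leq d'=d(T')$. If $d\leq\delta$, then $d'\leq2\delta$, and \eqref{eq:twelve} gives $\norm{G(T)-G(T')}\leq36\delta$. If $d>\delta$, put $\theta=\delta/d<1$. All the numbers $a_n(T)$ and $a_n(T')$ are at least $d$, so
\begin{equation*}
    (1+\theta)^{-1}\leq\frac{d'}{d}\cdot\frac{a_n(T)}{a_n(T')}\leq(1+\theta)^2.
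\end{equation*}
Hence $D_{T'}=(I+W)D_T$ for a diagonal operator $W$ with $\norm W\leq\theta$. It follows that
\begin{align*}
    \norm{G(T')-G(T)}
    &\leq\norm{D_{T'}(T'-T)D_{T'}}+\norm{(I+W)G(T)(I+W)-G(T)}\\
    &\leq\delta+3\theta\cdot12d=37\delta.
\end{align*}
Thus $G$ is $37$-Lipschitz and $R$ is $38$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\ref{it:lip}$\Rightarrow$\ref{it:unif}. Restrict the retraction to $B_{A^{**}}$ and compose it with the $2$-Lipschitz map $a\mapsto a/\max\{1,\norm a\}$.

\ref{it:unif}$\Rightarrow$\ref{it:series}. This follows from Proposition~\ref{prop:trees} and Corollary~\ref{cor:obstruction}.

\ref{it:series}$\Rightarrow$\ref{it:lin}. By~\ref{F:dim}, we may refine the series so that its subhomogeneous quotients are homogeneous. All the quotients are separable and of type~I, hence nuclear. By~\ref{F:lift}, the Banach space $A$ is isomorphic to their direct sum. Finite powers of $C[0,1]\oplus\KK(\ell_2)$ are isomorphic to complemented subspaces of that space, so it suffices to treat a single quotient $B$.

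If $B$ is a subalgebra of $\KK(\ell_2)$, then by~\ref{F:socle} it is a countable $c_0$-sum of algebras $\KK(H_i)$ with each $H_i$ separable. This sum is the range of the block diagonal projection on $\KK(\bigoplus_iH_i)$, and so is isomorphic to a complemented subspace of $\KK(\ell_2)$.

If $B$ is $n$-homogeneous, represent it in $C(Z;\M_n)$ as in~\ref{F:fell}. The space $Z$ is metrisable because $B$ is separable. Integration with respect to Haar measure on the unitary group gives a bounded projection onto $B$, namely
\begin{equation*}
    (Pf)(\pi)=\int u^*\bigl(f(u\pi u^*)-f(0)\bigr)u\,du.
\end{equation*}
Finally, $C(Z;\M_n)$ is isomorphic to a complemented subspace of $C[0,1]$, since $C(Z;\M_n)\oplus C[0,1]$ is isomorphic to $C[0,1]$ by Milutin's theorem \cite[Section~4.4]{AlbiacKalton}.

\ref{it:lin}$\Rightarrow$\ref{it:lip}. The real space $C[0,1]$ is a Lipschitz retract of every metric space containing it \cite[Theorem~6]{Lindenstrauss}. Taking real and imaginary parts gives the same for the complex space. Together with Proposition~\ref{prop:compact}, this shows that $C[0,1]\oplus\KK(\ell_2)$ is a Lipschitz retract of its bidual. Now apply Lemma~\ref{lem:transfer}.

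\ref{it:sub}$\Rightarrow$\ref{it:series}. Apply the last assertion of Proposition~\ref{prop:trees} with $k=n$.

\ref{it:series}$\Rightarrow$\ref{it:sub}. Choose $n$ larger than $\ell$ and larger than the dimensions of all irreducible representations of the subhomogeneous quotients. Suppose that $B=C_0(\Omega;\M_n)$ is a subalgebra of $A$. Then $B\cap A_j=C_0(\Omega_j;\M_n)$ for open sets
\begin{equation*}
    \emptyset=\Omega_0\subseteq\Omega_1\subseteq\dots\subseteq\Omega_\ell=\Omega,
\end{equation*}
and $C_0(\Omega_j\setminus\Omega_{j-1};\M_n)$ embeds into $A_j/A_{j-1}$. If that quotient is one of the subhomogeneous ones, then $\Omega_j\setminus\Omega_{j-1}$ is empty. If it consists of compact operators, then $\Omega_j\setminus\Omega_{j-1}$ is discrete. Induction gives $\Omega^{(j)}\subseteq\Omega\setminus\Omega_j$, and hence $\Omega^{(n)}=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
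(a) Extensions of type~I algebras are of type~I, so~\ref{it:series} implies that $A$ is of type~I. A separable simple algebra of type~I is $\M_n$ or $\KK(\ell_2)$, and these satisfy~\ref{it:series}.

(b) If either algebra satisfies~\ref{it:series}, then $C^*_r(\Gamma)$ is of type~I, hence nuclear. Thus $\Gamma$ is amenable \cite{Lance}, and $C^*(\Gamma)=C^*_r(\Gamma)$ is of type~I. By Thoma's theorem \cite{Thoma}, $\Gamma$ is virtually abelian. Conversely, both algebras are subhomogeneous when $\Gamma$ is virtually abelian.

(c) If $K^{(n)}=\emptyset$, the ideals of functions vanishing on the sets $K^{(j)}$ form a series as in~\ref{it:series}. Otherwise~\ref{it:sub} fails, because the algebra contains $C(K;\M_n)$ for every $n$.
\end{proof}

Condition~\ref{it:series} is stable under the basic operations on $C^*$-algebras: one intersects the series with a subalgebra, maps it into a quotient, or concatenates two series. We therefore obtain the following.

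\begin{corollary}\label{cor:permanence}
The class of separable $C^*$-algebras which are Lipschitz retracts of their biduals is closed under $C^*$-subalgebras, quotients and extensions.
\end{corollary}

The class is not closed under tensor products, since it contains $C[0,1]$ and $\KK(\ell_2)$ but not $C([0,1];\KK(\ell_2))$. We can also deduce that membership depends only on the uniform structure of the unit sphere.

\begin{corollary}\label{cor:spheres}
Let $A$ be a separable $C^*$-algebra whose unit sphere is uniformly homeomorphic to that of a Banach space $Y$. If $B_Y$ is a uniformly continuous retract of $B_{Y^{**}}$, then $A$ satisfies all the conditions of Theorem~\ref{thm:main}.

In particular, the sphere of a separable $C^*$-algebra which is not of type~I is not uniformly homeomorphic to the sphere of $\KK(\ell_2)$, of a dual space, or of a separable space with an unconditional finite-dimensional decomposition.
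\end{corollary}

\begin{proof}
Homogeneous extension gives a uniform homeomorphism $F\colon B_A\to B_Y$ \cite[Proposition~2.9]{OdellSchlumprecht}. By local reflexivity, there are an ultrafilter $\mathcal V$ and a linear isometry $J\colon A^{**}\to A_{\mathcal V}$ which extends the diagonal embedding of $A$ into its ultrapower \cite[Proposition~6.7]{Heinrich}. Let $F_{\mathcal V}$ be the uniformly continuous map induced by $F$ between the balls of the ultrapowers, and let $Q\colon Y_{\mathcal V}\to Y^{**}$ be the weak star limit map. If $R\colon B_{Y^{**}}\to B_Y$ is a uniformly continuous retraction, then $F^{-1}RQF_{\mathcal V}J$ is a uniformly continuous retraction of $B_{A^{**}}$ onto $B_A$.

The spaces in the last assertion are Lipschitz retracts of their biduals, by Proposition~\ref{prop:compact}, the canonical projection, and \cite[Theorem~5.2]{Kalton2012}, respectively.
\end{proof}

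\begin{remark}
The dual of $C([0,\omega^\omega];\KK(\ell_2))$ is the $\ell_1$-sum of countably many copies of the trace class, and so has a Schauder basis. By \cite[Theorem~1.4]{JRZ}, this counterexample therefore has a shrinking basis.
\end{remark}

\begin{remark}
The obstruction also applies to Banach lattices. Let $E_n$ be the space of real $n\times n$ matrices, normed by the largest Euclidean norm of a row or a column. This lattice norm is dominated by the operator norm and is invariant under conjugation by permutation matrices. It dominates every entry, and it gives $\Delta$ norm at most $2$. The proof of Proposition~\ref{prop:matrices} uses nothing else about the norm. Hence the $c_0$-sum of all the spaces $C(T_k;E_n)$ is a Banach lattice with separable dual whose ball is not a uniformly continuous retract of its bidual ball.
\end{remark}

\begin{remark}
Separability is essential in Theorem~\ref{thm:main}, because every von Neumann algebra is linearly complemented in its bidual. We do not obtain a linear characterisation for arbitrary separable Banach spaces. In particular, our method does not decide the problem for the disc algebra or for $C^1([0,1]^2)$.
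\end{remark}

\end{document}
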